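\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{Convention}{Convention}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
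\newcommand{\tH}{\widetilde H}
\newcommand{\tX}{\widetilde X}
\newcommand{\hU}{\widehat U}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\La}{\Lambda}
\newcommand{\pD}{{}^{1/2}\mathrm D}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Self-dual t-structure and completed homology]
{Self-dual t-structure and the completed homology of compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strict codimension inequality of the Calegari--Emerton conjecture
for compact Shimura varieties, by showing that their rational completed homology
satisfies the support conditions of Kashiwara's self-dual t-structure.
\end{abstract}

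\maketitle

\section*{Introduction}

Let $X=X_K$ be a compact Shimura variety of dimension $n$, attached to a reductive
group $G$ and to a level $K^pK$ with $K\subset G(\Q_p)$. Its completed homology
\[
\tH_j=\varprojlim_{K'\subset K}H_j(X_{K'}(\C),\Z_p)
\]
is finitely generated over the Iwasawa algebra $\La=\Z_p[[K]]$. The codimension of a
$\La$-module $M$ is the least $a$ with $\Ext^a_\La(M,\La)\ne0$. In this setting the
conjecture of Calegari and Emerton \cite[Conjecture 1.5]{CE} says that $\tH_j=0$ for
$j>n$, that $\tH_n$ is $p$-torsion free of codimension $0$, and that
\begin{equation}\label{eq:CE}
\codim\tH_{n-i}>i\qquad\text{for every }i\ge1.
\end{equation}
The vanishing was proved by Scholze \cite{S2} for Hodge type, by Hansen and Johansson
\cite{HJ} for pre-abelian type, by Rodr\'iguez Camargo \cite{RC2} after inverting $p$,
and by He \cite{He} in general. Together with Poincar\'e duality it gives the other
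assertions, but only with $\ge$ in \eqref{eq:CE}. These two properties cannot give more.
Indeed, if $M$ is a nonzero quotient of $\La$ by one nonzero element, then
$M[-1]\oplus\Ext^1_\La(M,\La)$ is a self-dual complex in non-negative degrees whose
$H^1$ has codimension $1$. As far as we know, \eqref{eq:CE} has remained open outside
special cases such as $i=n$. We prove it here for all compact Shimura varieties and all
primes.

The formulation of our rational estimate comes from Kashiwara \cite{K}. Over a commutative regular ring, the condition
$\codim H^i\ge i$ is dual to vanishing in negative degrees. He observed that giving the
codimension the weight $1/2$ produces a self-dual t-structure, indexed by half-integers.
Its two halves make sense for $A=\La[1/p]$ as well:
\begin{equation}\label{eq:half}
\begin{aligned}
\pD^{\le c}(A)&=\{M\mid \codim H^i(M)\ge2(i-c)\text{ for all }i\},\\
\pD^{\ge c}(A)&=\{M\mid \mathrm{RHom}_A(M,A)\in\pD^{\le -c}(A)\}.
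\end{aligned}
\end{equation}
Let $\sC$ be the self-dual complex with $H^i(\sC)=\tH_{n-i}$. We show that $\sC[1/p]$
lies in $\pD^{\le0}\cap\pD^{\ge0}$, and that its part in positive degrees lies in
$\pD^{\le-1/2}$. In other words (Theorem~\ref{th:rat}),
\[
\codim\tH_{n-i}[1/p]\ge 2i+1\qquad\text{for every }i\ge1.
\]
For the $p$-torsion, the factor $p$ supplies the missing unit of codimension, and
\eqref{eq:CE} follows (Theorem~\ref{th:int}). As a consequence, $\tH_n$ is torsion free
over $\La$, and $\tH_n[1/p]$ is isomorphic to its dual. We do not treat non-compact
Shimura varieties, and we do not prove the bound $2i+1$ for the $p$-torsion.

For abelian varieties, estimates with slope $2$ are due to Schnell \cite{Sn}, to Bhatt,
Schnell and Scholze \cite{BSS}, and to Roy Choudhury and Shuddhodan \cite{RS}. There the
coefficient ring is commutative, and one can work at the generic points of the supports.
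We test \eqref{eq:half} microlocally instead, as is done for constructible sheaves in
\cite[\S6]{K}. At a point $\xi$ of the dual Lie algebra, the geometric Sen theory of Pan
\cite{Pa} and Rodr\'iguez Camargo \cite{RC1,RC2} confines the cohomology to the inverse
image of the Springer fiber of $\xi$ under the Hodge--Tate period map. This fiber plays
the role of the zero set of a one-form in Green and Lazarsfeld \cite{GL}. The smallness
of the Grothendieck--Springer map then yields Kashiwara's inequality. A different
restriction on the cohomology outside the middle degree, concerning infinitesimal
characters, was obtained by Lan and Pan \cite{LP}.

Section~\ref{sec:dual} collects the formal consequences of duality.
Section~\ref{sec:micro} constructs the microlocal coefficient rings, and
Section~\ref{sec:small} estimates the Springer fibers. In Section~\ref{sec:HT} we state
the results that we use from $p$-adic geometry and construct affinoid coverings.
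Sections~\ref{sec:rat} and~\ref{sec:int} contain the rational and the integral theorem.

\begin{Convention}
Levels are neat. As usual, we assume that the maximal $\R$-split torus in the center of
$G$ is $\Q$-split, which holds for adjoint data and for data of Hodge type. Then
$\tX=\varprojlim X_{K'}\to X$ is a $K$-torsor. We fix embeddings of $\overline\Q$ into
$\C$ and $\C_p$. The group $K$ is a uniform pro-$p$ group, $\g=\Lie G(\Q_p)$ and
$d=\dim\g$. We put $\codim0=+\infty$.
\end{Convention}

\section{Duality over an Iwasawa algebra}\label{sec:dual}

Let $A$ be one of $\La$, $\La[1/p]$ and $\La/p$. We identify left and right modules by
$g\mapsto g^{-1}$, and put $\sD=\mathrm{RHom}_A(\,\cdot\,,A)$. The ring $A$ is Auslander
regular (\cite{V}, \cite{AB}). This means that it is Noetherian of finite global
dimension, and that every submodule of $\Ext^a_A(M,A)$ has codimension at least $a$, for
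$M$ finitely generated. It follows that the codimension of an extension is the minimum
of the codimensions of its two terms.

\begin{lemma}\label{lem:dual}
Let $M$ be a bounded complex of finitely generated $A$-modules.
\begin{enumerate}[\rm(i)]
\item If $H^i(\sD M)=0$ for $i<0$, then $\codim H^i(M)\ge i$ for all $i$.
\item If $\codim H^i(M)>i$ for all $i\ge1$, then $H^0(\sD M)\to\Hom_A(H^0(M),A)$ is
injective. If $\codim H^i(M)\ge2i+1$ for all $i\ge1$, it is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the spectral sequence $E_2^{a,b}=\Ext^a(H^{-b}(M),A)\Rightarrow H^{a+b}(\sD M)$.
Applied to $\sD M$, it shows in case (i) that $H^i(M)$ is built from subquotients of
modules $\Ext^a(\,\cdot\,,A)$ with $a\ge i$. This gives (i). The map in (ii) is the edge
map. Its kernel is built from subquotients of $\Ext^a(H^a(M),A)$ with $a\ge1$, and its
cokernel from subquotients of $\Ext^{a+1}(H^a(M),A)$ with $a\ge1$.
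\end{proof}

A triangulation of $X(\C)$ gives a bounded complex $\sC$ of finite free right
$\La$-modules such that
\[
H^{n+i}(X(\C),V)=H^i(\sC\otimes_\La V)
\]
for every left $\La$-module $V$, regarded as a local system. By Poincar\'e duality,
\begin{equation}\label{eq:PD}
H^i(\sC)\simeq\tH_{n-i}\quad\text{and}\quad\sD\sC\simeq\sC.
\end{equation}
Let $K'\subset K$ be open and $\La'=\Z_p[[K']]$. As a complex over $\La'$, $\sC$ is the
complex attached to $X_{K'}$. Since $\Hom_{\La'}(\La,\La')\simeq\La$, we also have
\begin{equation}\label{eq:res}
\Ext^a_\La(M,\La)\simeq\Ext^a_{\La'}(M,\La').
\end{equation}
So the codimension does not change when $K$ is shrunk.

\section{Microlocalization}\label{sec:micro}

The rings in this section are variants of those of Schneider and Teitelbaum \cite{ST} and
of Ardakov and Wadsley \cite{AW}. We use two results of \cite{ST}.
\begin{enumerate}[\rm(a)]
\item A filtered homomorphism between complete filtered rings with Noetherian graded
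rings is flat if the graded homomorphism is flat \cite[\S1]{ST}.
\item The algebra $D(K)=\varprojlim D_r(K)$ of locally analytic distributions is
Fr\'echet--Stein and faithfully flat over $\La[1/p]$ \cite[\S\S4, 5]{ST}. Hence, if $N$ is
finitely generated over $\La$ and $N[1/p]\ne0$, then $D_r(K)\otimes_\La N\ne0$ for one of
the Banach algebras $D_r(K)$.
\end{enumerate}

Let $E\subset\C_p$ be a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue
field $k$. Let $\fl\subset\g\otimes E$ be an $\OO_E$-lattice closed under the bracket, and
let $\fl^*$ be the affine space $\Hom_{\OO_E}(\fl,\bar k)$. Choose a $\Z_p$-lattice
$\h\subset\g\cap\fl$ closed under the bracket. For large $m$, put $K_m=\exp(p^m\h)$ and
$\La_m=\Z_p[[K_m]]$.

For a Lie lattice $\fa\subset\g\otimes E$, let $\hU(\fa)^\circ$ be the $p$-adic completion
of its enveloping algebra, and $\hU(\fa)=\hU(\fa)^\circ[1/p]$. We set
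\[
A_m^\circ=\hU(p^{m-2}\fl)^\circ,\qquad A_m=A_m^\circ[1/p].
\]
The exponential series maps $K_m$ to $1+p^2A_m^\circ$ and defines $\La_m\to A_m^\circ$.
We identify $A_m^\circ/\varpi$ with the commutative ring $k[\fl^*]$, so that $p^{m-2}y$
corresponds to the linear function $y\in\fl$.

\begin{lemma}\label{lem:flat}
For large $m$, the ring $A_m$ is left and right flat over $\La_m$.
\end{lemma}

\begin{proof}
Put $\fa=p^{m-2}\h\otimes\OO_E$ and $\fb=p^{m-2}\fl$. Then $\fa\subset\fb$, and
$[\fb,\fb]\subset p\fa$ for large $m$.

(i) We show that $\La_m\to\hU(\fa)$ is flat. Take a basis $y_j$ of $p^{m-2}\h$, and put
$b_j=\exp(p^2y_j)-1$. Every element of $\La_m$ is uniquely a series
$\sum c_\alpha b^\alpha$ with $c_\alpha\in\Z_p$. In $\hU(\fa)^\circ$ we have
$b_j\equiv p^2y_j\bmod p^3$. So the $\varpi$-adic filtration of $\hU(\fa)$ induces a
complete filtration on $\La_m$, and the graded homomorphism is
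\[
\F_p[\bar p,\bar b_1,\dots,\bar b_d]\to k[\bar\varpi^{\pm1},\bar b_1,\dots,\bar b_d].
\]
This is flat, and (a) applies.

(ii) We show that $\hU(\fa)\to\hU(\fb)$ is flat, by an argument of Berthelot \cite{Be}.
Take a basis $e_j$ of $\fb$ such that suitable multiples of the $e_j$ form a basis of
$\fa$. Expansion in the monomials $e^\alpha$ shows that $\hU(\fa)\subset\hU(\fb)$, and
that
\[
T:=\hU(\fa)\cap\hU(\fb)^\circ=\hU(\fa)^\circ+U(\fb).
\]
Filter $T$ by the submodules $\sum_{|\alpha|\le s}\hU(\fa)^\circ e^\alpha$. Since
$[\fb,\fb]\subset\fa$, the graded ring is a quotient of a polynomial ring in $d$ central
variables over the Noetherian ring $\hU(\fa)^\circ$. Hence $T$ is Noetherian, and its
$p$-adic completion $\hU(\fb)^\circ$ is flat over it. Finally $T[1/p]=\hU(\fa)$.
\end{proof}

Let $M$ be a finitely generated right $\La$-module. Let $M^\circ$ be the image of
$M\otimes_{\La_m}A_m^\circ$ in $M\otimes_{\La_m}A_m$. We denote by $\Ch_m(M)\subset\fl^*$
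the support of $M^\circ/\varpi$.

\begin{prop}\label{prop:Ch}
For large $m$, we have $\codim\Ch_m(M)\le\codim M[1/p]$.
\end{prop}

\begin{proof}
We may assume that $c=\codim M[1/p]$ is finite. Put $N=\Ext^c_\La(M,\La)$, and choose $r$
with $D_r(K)\otimes_\La N\ne0$ by (b). For large $m$, the lattice $p^{m-2}\fl$ lies in the
unit ball of $D_r(K)\otimes E$. This gives a homomorphism $A_m\to D_r(K)\otimes E$. For
large $m$ it extends the natural map on $\La_m$, because $\gamma=\exp(\log\gamma)$ holds
in $D_r(K)$ for $\gamma$ near $1$. So the nonzero map
$N\to(D_r(K)\otimes E)\otimes_\La N$ factors through $A_m\otimes_{\La_m}N$. By
\eqref{eq:res} and Lemma~\ref{lem:flat},
\[
\Ext^c_{A_m}(M\otimes_{\La_m}A_m,A_m)\simeq A_m\otimes_{\La_m}N\ne0.
\]
Thus the finitely generated module $\Ext^c_{A_m^\circ}(M^\circ,A_m^\circ)$ is nonzero. By
Nakayama's lemma, so is its reduction modulo $\varpi$. As $M^\circ$ has no
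$\varpi$-torsion, this reduction embeds in $\Ext^c_{k[\fl^*]}(M^\circ/\varpi,k[\fl^*])$.
Hence the support of $M^\circ/\varpi$ has codimension at most $c$.
\end{proof}

Let $f\in k[\fl^*]$ be nonzero, with a lift $\tilde f\in A_m^\circ$. The operator
$\operatorname{ad}\tilde f$ is nilpotent on $A_m^\circ/\varpi^s$, so the powers of
$\tilde f$ form an Ore set there. Put
\[
R_f^\circ=\varprojlim_s\,(A_m^\circ/\varpi^s)[\tilde f^{-1}],\qquad R_f=R_f^\circ[1/p].
\]
The ring $R_f^\circ$ is complete and has no $\varpi$-torsion, and
$R_f^\circ/\varpi=k[\fl^*][f^{-1}]$. Left multiplication makes $R_f$ a locally analytic
Banach representation of $K_m$. It is trivial on $R_f^\circ/p$, and its derivative is left
multiplication by $\g$.

\begin{corollary}\label{cor:detect}
If $m$ is large and $f$ does not vanish identically on $\Ch_m(H^i(\sC))$, then
$H^i(\sC\otimes_{\La_m}R_f)\ne0$.
\end{corollary}

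\begin{proof}
Put $M=H^i(\sC)$. By (a), $R_f^\circ$ is flat over $A_m^\circ$. Therefore
$M^\circ\otimes_{A_m^\circ}R_f^\circ$ has no $\varpi$-torsion. Its reduction
$(M^\circ/\varpi)[f^{-1}]$ is nonzero. So $M\otimes_{\La_m}R_f\ne0$, and this module is
$H^i(\sC\otimes_{\La_m}R_f)$ by Lemma~\ref{lem:flat}.
\end{proof}

\section{Dimension of the Springer fibers}\label{sec:small}

From now on $E$ splits $G$. Let $\mathcal G$ be the product of a simply connected
Chevalley group and a split torus over $\OO_E$, with an identification
$\Lie\mathcal G_E=\g\otimes E$. We take $\fl=\Lie\mathcal G$.

Let $\cP$ be the scheme of parabolic subgroups of $\mathcal G$ whose generic fiber is the
target of the Hodge--Tate period map. It is smooth and projective of relative dimension
$n$. The Lie algebras of the unipotent radicals form a subbundle
$\fn\subset\fl\otimes\OO_\cP$ of rank $n$. Its fibers are abelian, because the Hodge
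cocharacter is minuscule. The line bundle $\ell=(\det\fn)^{-1}$ is ample. It is generated
by the Pl\"ucker coordinates $s_J$ with respect to a basis of $\fl$.

For $\xi\in\fl^*$ and $i\ge1$, put
\[
\cP^\xi=\{x\in\cP_{\bar k}\mid \xi|_{\fn_x}=0\},\qquad
\Sigma_i=\{\xi\in\fl^*\mid\dim\cP^\xi\ge i\}.
\]
The set $\Sigma_i$ is closed. The next lemma is the classical smallness of the
Grothendieck--Springer map (cf.\ \cite{BM}). We give the proof, since we need it on the
dual Lie algebra and in every characteristic.

\begin{lemma}\label{lem:small}
We have $\codim\Sigma_i\ge2i+1$ for $i\ge1$.
\end{lemma}

\begin{proof}
We work over $\bar k$, with a maximal torus $\mathcal T$. As the derived group is simply
connected, the coroots $H_\alpha$ are nonzero in $\Lie\mathcal T$. Choose
$\xi_0\in\fl^*$ that vanishes on the root spaces and on no $H_\alpha$. Every
$\mathcal T$-fixed point $x$ of $\cP$ lies in $\cP^{\xi_0}$. The tangent space of
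$\cP^{\xi_0}$ at $x$ is the left kernel of the pairing $(u,v)\mapsto\xi_0([u,v])$ between
$T_x\cP$ and $\fn_x$. In root bases this pairing is diagonal with entries
$\pm\xi_0(H_\alpha)$, so $x$ is isolated. Each component of $\cP^{\xi_0}$ contains a fixed
point. Hence $\xi_0\notin\Sigma_1$.

Let $Y=\{(x,x',\xi)\mid x,x'\in\cP^\xi\}$. An orbit $O$ of $\mathcal G$ in $\cP\times\cP$
contains a $\mathcal T$-fixed pair $(x,x')$, and counting roots gives
$\dim O=\dim(\fn_x+\fn_{x'})$. The part of $Y$ above $O$ is a vector bundle of rank
$d-\dim(\fn_x+\fn_{x'})$. So it is irreducible of dimension $d$, and it contains
$(x,x',\xi_0)$. It follows that the part of $Y$ above $\Sigma_i$ has dimension at most
$d-1$. Its fibers over $\Sigma_i$ have dimension at least $2i$.
\end{proof}

\section{The Hodge--Tate period map}\label{sec:HT}

\subsection{Banach local systems}
We regard $X$ as a rigid space over $\C_p$, and write $\nu$ for the projection from its
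pro-\'etale site to its \'etale site. Tate twists are trivialized. A $\Q_p$-Banach
representation $V$ of $K$, with stable unit ball $V^\circ$, defines pro-\'etale sheaves
$\cV^+=V^\circ\hot\hO^+$ and $\cV=\cV^+[1/p]$.

\begin{theorem}[Rodr\'iguez Camargo \cite{RC1,RC2}]\label{th:Sen}
There is a $K$-equivariant period map $\pi\colon\tX\to\cP_{\C_p}^{\rm an}$ with the
following properties.
\begin{enumerate}[\rm(i)]
\item The geometric Sen morphism of the torsor $\tX\to X$ is a $K$-equivariant isomorphism
from $T_X\otimes\hO$ onto $\pi^*\fn\subset\g\otimes\hO$.
\item If $V$ is locally analytic, then $R^j\nu_*\cV\simeq\nu_*\mathcal H^j$, where
$\mathcal H^j$ is the $j$-th cohomology sheaf of the Higgs complex
$\cV\otimes\Omega_X^\bullet$. On $\tX$, this is the Koszul complex for the action of
$\pi^*\fn$ on $V\hot\hO$ given by the derivative of $V$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:almost}
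\begin{enumerate}[\rm(i)]
\item {\rm(Scholze \cite{S1})} The map
$H^j(X,\F_p)\otimes\OO_{\C_p}/p\to H^j(X,\OO^+/p)$ is an almost isomorphism.
\item {\rm(Zavyalov \cite{Z})} If $U$ is an affinoid of dimension $n$ over $\C_p$, then
$H^j(U,\OO^+/p)$ is almost zero for $j>n$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:Banach}
Assume that $K$ acts trivially on $V^\circ/p$. Then
\begin{enumerate}[\rm(i)]
\item $H^{n+i}(X,\cV)\simeq H^i(\sC\otimes_\La(V\hot\C_p))$,
\item $H^j(U,\cV)=0$ for every affinoid open $U\subset X$ and $j>n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a derived $p$-complete complex over $\OO_{\C_p}$ such that $H^j(N/p)$ is almost
zero. Then $H=p^{1/2}H^j(N)$ is derived complete and satisfies $H=p^{1/2}H$. Hence $H=0$,
and $H^j(N)[1/p]=0$.

The sheaf $\cV^+/p$ is a direct sum of copies of $\OO^+/p$, and cohomology on $X$ and on
$U$ commutes with direct sums. By Theorem~\ref{th:almost}, the preceding remark applies to
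$\RG(U,\cV^+)$ for $j>n$, and to the cone of
$\RG(X,V^\circ)\hot\OO_{\C_p}\to\RG(X,\cV^+)$ for all $j$. Finally,
$\RG(X,V^\circ)\simeq\sC[-n]\otimes_\La V^\circ$ by the comparison of \'etale and singular
cohomology modulo each $p^s$.
\end{proof}

These statements apply equally to $X_{K_m}$. If $V$ is a Banach space over $E$, they also
hold for the direct summands $V\hot_E\hO$ and $V\hot_E\C_p$.

\subsection{Affinoid coverings}
We shrink $K$ so that it acts trivially on $\fl/p^2$. The canonical bundle $L$ of $X$ is
ample. By Theorem~\ref{th:Sen}\,(i), we have $L\otimes\hO\simeq\pi^*\ell$ on $\tX$,
equivariantly for $K$. The integral structure of $\ell$ thus gives $K$-invariant norms
$\|\cdot\|$ on the powers of $L\otimes\hO$. The sections $\tilde s_J=\pi^*s_J$ satisfy
\begin{equation}\label{eq:inv}
\max_J\|\tilde s_J\|=1,\qquad\|g^*\tilde s_J-\tilde s_J\|\le|p|^2\quad(g\in K).
\end{equation}
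Inequalities between norms are meant at all points of rank one.

We shall approximate these sections at finite level, in the manner of Scholze's
substitutes for Hasse invariants \cite{S2}. The following theorem lets us do so for an
arbitrary Shimura datum and an arbitrary lattice $\fl$.

\begin{theorem}[Witaszek \cite{W}]\label{th:W}
Let $F/\Q_p$ be finite. A line bundle on a projective $\OO_F$-scheme is semiample if it is
semiample on the generic fiber and on the special fiber.
\end{theorem}

\begin{prop}\label{prop:cover}
There is an integer $N\ge1$ with the following property. Let $\sigma_1,\dots,\sigma_i$ be
linear combinations of the $s_J^N$ with coefficients in $\overline\Z_p$. Then there are
affinoid opens $U_1,\dots,U_i$ of $X$, a quasi-compact open $W$, and a real number
$\rho<1$, such that
\[
X=W\cup U_1\cup\dots\cup U_i
\]
and $\|\pi^*\sigma_a\|\le\rho$ above $W$ for all $a$.
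\end{prop}

\begin{proof}
(i) \emph{Local approximation.} Let $x$ be a point of the Berkovich space of $X$. Choose a
geometric point of $\tX$ above it, with values in the completed algebraic closure of the
residue field of $x$. The values of the $\tilde s_J$ there can be approximated over a
finite extension of the residue field of the henselian local ring at $x$. So there are a
neighborhood $U$ of $x$, a finite \'etale cover $U'\to U$ with a single point $x'$ above
$x$, and sections $a_J\in H^0(U',L)$, such that
\begin{equation}\label{eq:appr}
\|a_J-\tilde s_J\|<|p|
\end{equation}
at one point of $U'\times_X\tX$ above $x'$. The group $K$ permutes these points
transitively, so \eqref{eq:appr} holds at all of them by \eqref{eq:inv}. The norms are
continuous, and $U'\times_X\tX\to U$ is a proper map of topological spaces. After shrinking
$U$ to an affinoid neighborhood of $x$, we may therefore assume that \eqref{eq:appr} holds
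everywhere. If $e$ is the degree of $U'\to U$, the norm
$t_J=\mathrm{Nm}(a_J)\in H^0(U,L^e)$ satisfies $\|t_J-\tilde s_J^{\,e}\|\le|p|$.

By compactness, and by taking powers, we obtain an integer $N$, a finite covering by
affinoids $U_\beta$, and sections $t_{\beta J}\in H^0(U_\beta,L^N)$ with
\begin{equation}\label{eq:t}
\|t_{\beta J}-\tilde s_J^N\|\le|p|.
\end{equation}
Since $\overline\Q_p$ is dense in $\C_p$, we may choose all these data over a finite
extension $F$ of $\Q_p$. We enlarge $F$ so that it contains the coefficients of the
$\sigma_a$. This does not change $N$.

(ii) \emph{A model.} By \eqref{eq:inv} and \eqref{eq:t}, we have
$\max_J\|t_{\beta J}\|=1$. So $U_{\beta J}=\{\|t_{\beta J}\|=1\}$ is a rational subset of
$U_\beta$, and these subsets cover $X$. By Raynaud's theory \cite{BL}, an admissible
blowing-up of a projective model, followed by normalization, gives a normal projective
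$\OO_F$-model $\fX$ such that each $U_{\beta J}$ is the generic fiber of an open subscheme
of the formal completion. By normality, the functions on such an open subscheme are
exactly the functions bounded by $1$ on its generic fiber.

Hence the local generators $t_{\beta J}$ on $U_{\beta J}$ define a line bundle $\cL$ that
extends $L^N$. It is algebraic by formal GAGA. By \eqref{eq:t}, the $t_{\beta J}$ glue to
sections $\bar t_J\in H^0(\fX,\cL/p)$, which generate $\cL/p$. As $L$ is ample,
Theorem~\ref{th:W} shows that $\cL$ is semiample.

(iii) \emph{Lifting.} Write $\cL^{N_0}=\varphi^*\OO(1)$ for a morphism $\varphi$ to a
projective space over $\OO_F$. It is finite on the generic fiber, so
$R^1\varphi_*\OO_\fX$ is killed by some $p^r$. By Serre vanishing, $p^r$ kills
$H^1(\fX,\cL^{N'})$ for every large multiple $N'$ of $N_0$. Fix such an $N'$ divisible by
$p^r$.

Let $\bar t\in H^0(\fX,\cL/p)$. The $N'$-th powers of local lifts of $\bar t$ glue to a
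section of $\cL^{N'}/p^{r+1}$. The obstruction to lifting $\bar t^{N'}$ to
$H^0(\fX,\cL^{N'})$ is $p^r$ times the obstruction to lifting this section. So it
vanishes.

(iv) Let $u_J\in H^0(\fX,\cL^{N'})$ lift $\bar t_J^{N'}$. Then $\max_J\|u_J\|=1$. If
$\sigma_a=\sum c_{aJ}s_J^N$, let $v_a$ lift $(\sum c_{aJ}\bar t_J)^{N'}$. Then
$\|v_a-\pi^*\sigma_a^{N'}\|\le|p|$. Put
\begin{align*}
U_a&=\{|p\,u_J|\le|v_a|\text{ for all }J\},\\
W&=\textstyle\bigcup_J\{|u_{J'}|\le|u_J|\text{ and }|v_a|\le|p\,u_J|
\text{ for all }J',a\}.
\end{align*}
These sets cover $X$. The sections $v_a$ and $u_J$ define a finite morphism from $X$ to a
projective space, and $U_a$ is the inverse image of a closed polydisc. So $U_a$ is
affinoid. Above $W$ we have $\|\pi^*\sigma_a\|\le|p|^{1/N'}$.
\end{proof}

\section{The self-dual estimate: rational case}\label{sec:rat}

\begin{theorem}\label{th:rat}
For every $i\ge1$, the codimension over $\La[1/p]$ satisfies
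\[
\codim\tH_{n-i}[1/p]\ \ge\ \codim\Sigma_i\ \ge\ 2i+1.
\]
In particular, $\sC[1/p]$ belongs to $\pD^{\le0}(\La[1/p])\cap\pD^{\ge0}(\La[1/p])$.
\end{theorem}

In view of Section~\ref{sec:micro}, the main point is a vanishing statement at a single
covector.

\begin{prop}\label{prop:van}
Let $i\ge1$, $\xi\in\fl^*\setminus\Sigma_i$, and let $m$ be large. After an unramified
extension of $E$, there is $f\in k[\fl^*]$ with $f(\xi)\ne0$ and
$H^i(\sC\otimes_{\La_m}R_f)=0$.
\end{prop}

\begin{proof}
(i) \emph{Choice of $f$.} Let $N$ be as in Proposition~\ref{prop:cover}. The $s_J^N$ have
no common zero, and $\dim\cP^\xi\le i-1$. So there are $i$ linear combinations
$\sigma_1,\dots,\sigma_i$ of the $s_J^N$ whose common zero scheme $Z$ in the special fiber
does not meet $\cP^\xi$. The set
\[
\{\eta\in\fl^*\mid\cP^\eta\cap Z\ne\emptyset\}
\]
is closed, since $Z$ is proper, and it does not contain $\xi$. Choose a polynomial $f$ that
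vanishes on this set and not at $\xi$. After an unramified extension of $E$, the
coefficients of $f$ lie in $k$ and those of the $\sigma_a$ in $\OO_E$.

Put $X'=X_{K_m}$ and $\cV=R_f\hot_E\hO$, a pro-\'etale sheaf on $X'$. Take the covering of
Proposition~\ref{prop:cover}, and denote its inverse image in $X'$ by the same letters
$W,U_1,\dots,U_i$. The $U_a$ are still affinoid.

(ii) \emph{We have $R\nu_*\cV=0$ on $W$.} By Theorem~\ref{th:Sen}\,(ii), it suffices to
show that the Koszul complex is exact on a basis of the pro-\'etale site of
$W\times_{X'}\tX$. We take the affinoid perfectoids $S=\operatorname{Spa}(B,B^+)$ such that
$\pi(S)$ specializes into an affine open $\cP'\subset\cP$ on which $\ell$ and $\fn$ are
free. Then $\pi$ induces $\Spec B^\circ\to\cP'$. Let $y_1,\dots,y_n$ be a basis of $\fn$ on
$\cP'$. We have $\cV(S)=R_f\hot_EB$. Up to rescaling, the complex in question is obtained by
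inverting $p$ in the Koszul complex of the commuting elements
\[
p^{m-2}y_1,\dots,p^{m-2}y_n\in R_f^\circ\hot_{\OO_E}B^\circ,
\]
which act by left multiplication.

Choose $\delta\in\OO_{\C_p}$ with $\max(\rho,|\varpi|)\le|\delta|<1$. Modulo $\delta$, the
ring above becomes the commutative ring
\begin{equation}\label{eq:ring}
k[\fl^*][f^{-1}]\otimes_kB^\circ/\delta.
\end{equation}
The $\sigma_a$ are divisible by $\delta$ in $B^\circ$, so $\Spec B^\circ/\delta\to\cP'$
factors through $Z\cap\cP'$. Our elements reduce to the pull-backs of the functions
$(\eta,x)\mapsto\eta(y_j(x))$ on $\{f\ne0\}\times(Z\cap\cP')$. By the choice of $f$, these
functions have no common zero. Hence they generate the unit ideal of \eqref{eq:ring}, and
the Koszul complex is exact modulo $\delta$. Its terms are $\delta$-adically complete and
have no $\delta$-torsion. So it is exact.

(iii) Put $U=U_1\cup\dots\cup U_i$. By (ii), the sheaf $\cV$ has no cohomology on $W$ and
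none on $W\cap U$. Therefore $\RG(X',\cV)\simeq\RG(U,\cV)$. All intersections of the $U_a$
are affinoid, as $X'$ is separated. By Lemma~\ref{lem:Banach}\,(ii), they have no
cohomology in degrees greater than $n$. The alternating \v Cech complex of a covering by
$i$ open sets lies in degrees at most $i-1$. Thus $H^{n+i}(X',\cV)=0$.

Lemma~\ref{lem:Banach}\,(i) now gives $H^i(\sC\otimes_{\La_m}(R_f\hot_E\C_p))=0$. The
inclusion $E\subset\C_p$ has a continuous $E$-linear retraction, so
$H^i(\sC\otimes_{\La_m}R_f)$ is a direct summand of this group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rat}]
Take $m$ large. An unramified extension of $E$ changes neither $\Ch_m$ nor $\Sigma_i$.
Corollary~\ref{cor:detect} and Proposition~\ref{prop:van} therefore give
\[
\Ch_m(H^i(\sC))\subset\Sigma_i.
\]
The two inequalities follow from Proposition~\ref{prop:Ch} and Lemma~\ref{lem:small}. They
imply $\sC[1/p]\in\pD^{\le0}$. By \eqref{eq:PD}, we then have $\sC[1/p]\in\pD^{\ge0}$ as
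well.
\end{proof}

\section{The strict inequality: integral case}\label{sec:int}

To control the $p$-torsion we use the known vanishing theorem. It was not needed in
Section~\ref{sec:rat}.

\begin{theorem}[\cite{S2} for Hodge type, \cite{HJ} for pre-abelian type, \cite{He} in
general]\label{th:van}
We have $\varinjlim_{K'}H^j(X_{K'}(\C),\F_p)=0$ for $j>n$.
\end{theorem}

\begin{theorem}\label{th:int}
We have $\codim_\La\tH_{n-i}>i$ for every $i\ge1$.
\end{theorem}

\begin{proof}
Put $\Omega=\La/p$ and $M=H^i(\sC)$. By Theorem~\ref{th:van} and duality, the self-dual
complex $\sC/p$ has no cohomology in negative degrees. Lemma~\ref{lem:dual}\,(i) gives
$\codim_\Omega H^i(\sC/p)\ge i$. Since $M/p$ embeds in $H^i(\sC/p)$, we get
$\codim_\Omega M/p\ge i$.

Let $T\subset M$ be the $p$-power torsion, and $M'=M/T$. The sequence
$0\to T/p\to M/p\to M'/p\to0$ is exact. So $T/p$ and $M'/p$ have codimension at least $i$
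over $\Omega$.

The module $T$ has a finite filtration whose graded pieces are quotients of $T/p$. For an
$\Omega$-module $N$, we have $\Ext^{a+1}_\La(N,\La)\simeq\Ext^a_\Omega(N,\Omega)$. Hence
$\codim_\La T\ge i+1$.

For $a\le i$, we have $\Ext^{a-1}_\La(M',\Omega)=\Ext^{a-1}_\Omega(M'/p,\Omega)=0$. So $p$
acts injectively on $\Ext^a_\La(M',\La)$. By Theorem~\ref{th:rat}, this module becomes zero
after inverting $p$. Thus it is zero, and $\codim_\La M'\ge i+1$.
\end{proof}

This establishes \eqref{eq:CE}, which was the remaining part of the Calegari--Emerton
conjecture for compact Shimura varieties.

\begin{corollary}
The map $\tH_n\to\Hom_\La(\tH_n,\La)$ given by Poincar\'e duality is injective, and it is
bijective after inverting $p$. In particular, $\tH_n$ is torsion free over $\La$, and
$\tH_n[1/p]$ is reflexive.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:dual}\,(ii) to $\sC$ and to $\sC[1/p]$, using \eqref{eq:PD} and
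Theorems~\ref{th:int} and~\ref{th:rat}.
\end{proof}

\begin{example}
Assume that $G^{\rm ad}(\R)$ is the product of $PU(n,1)$ and a compact group, so that $X$
is a union of ball quotients. Then $\cP=\mathbb P^n$. The component of $\xi$ in the dual of
the corresponding factor $\mathfrak{sl}_{n+1}$ is a matrix modulo scalars, and $\cP^\xi$ is
the set of its eigenlines. So $\Sigma_i$ consists of the $\xi$ with an eigenspace of
dimension at least $i+1$, and it has codimension $(i+1)^2-1$. Theorem~\ref{th:rat} gives
\[
\codim\tH_{n-i}[1/p]\ge i(i+2)\qquad(1\le i\le n).
\]
If there is no compact factor, then $\tH_0[1/p]$ has codimension
$\dim G^{\rm der}=n(n+2)$, and equality holds for $i=n$. For $n=1$, this shows that the
bound $2i+1$ is attained by the compact Shimura curves over $\Q$.
\end{example}

\end{document}
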